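\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hI}{\widehat{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The group generated by generalized Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

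\begin{abstract}
Every loop on a compact oriented surface with one boundary component defines a generalized Dehn twist, which is an automorphism of the completed group ring of the fundamental group. We determine all the relations among these automorphisms. The group they generate is the semidirect product of the mapping class group and the right-angled Artin group on the primitive non-simple curves, in which disjoint curves commute. More generally, we give a presentation of the group generated by all real powers of generalized Dehn twists. We also show that a product of generalized Dehn twists is induced by a homology cobordism only if it is a mapping class.
\end{abstract}

\section{Introduction}

Dehn twists along simple closed curves generate the mapping class group of a surface, and the structure of that group is encoded in the relations among them, such as the braid, chain and lantern relations. Let $\Sigma$ be a compact connected oriented surface of positive genus with one boundary component, $\pi$ its fundamental group, and $\M$ its mapping class group. By a formula of Kawazumi and Kuno \cite{KK1}, the Dehn twist along a simple closed curve $\gamma$ acts on the completed group ring of $\pi$ as the exponential of a derivation $D_\gamma$ built from $\frac12(\log\gamma)^2$. This derivation exists for every loop $\gamma$, and $t_\gamma=\exp(D_\gamma)$ is the generalized Dehn twist of \cite{Ku}. It belongs to the one-parameter group $t_\gamma^r=\exp(rD_\gamma)$, $r\in\R$.

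Our aim is to find all the relations among these automorphisms. Since $t_{\gamma^m}=t_\gamma^{m^2}$, we need only consider non-trivial loops that are not proper powers, and we call their unoriented free homotopy classes \emph{curves}. For an additive group $R$ with $\Z\subset R\subset\R$, let $\W_R$ be the group generated by the $t_\gamma^r$ with $r\in R$. It contains $\M$. We prove the following.
\begin{enumerate}
\item Every relation in $\W_R$ follows from the relations of $\M$ and the evident ones: $t_\gamma^rt_\gamma^{r'}=t_\gamma^{r+r'}$, twists along disjoint curves commute, and $ft_\gamma^rf^{-1}=t_{f(\gamma)}^r$ for $f\in\M$ (Theorem \ref{main}).
\item In particular, the twists along non-simple curves generate the right-angled Artin group $\mathcal A$ of the disjointness graph of these curves, and the group generated by all generalized Dehn twists is
\[
\W_\Z=\mathcal A\rtimes\M
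\]
(Corollary \ref{raag}).
\item An element of $\W_\Z$ is induced by a homology cobordism of $\Sigma$ if and only if it lies in $\M$ (Theorem \ref{cob}).
\end{enumerate}

The earlier non-realizability results concern a single twist. Kuno \cite{Ku} showed that the twist along a figure eight is not a mapping class, by reducing the problem to one candidate relation $t_\gamma=t_{C_1}^2t_{C_2}^2t_{C_3}^{-1}$ and refuting it. Kawazumi and Kuno \cite{KK2} treated non-simple generic loops with a $\pi_1$-injective regular neighborhood. The statement that $t_\gamma\in\M$ only for powers of simple closed curves is posed as a question in \cite{Ku} and as a conjecture in \cite[\S3]{KMT}. It is the case of words with one letter in (2). The group $\W_\Z$ was studied by Kuno and Massuyeau \cite{KM}, who showed that twists along null-homologous curves agree with homology cobordisms on certain nilpotent quotients of $\pi$. By (3), the two enlargements of $\M$ that they compare have only $\M$ in common. The group $\W_\Q$ is dense in the group of all boundary-preserving automorphisms of the Malcev completion of $\pi$ \cite{KMT}, so (1) gives a presentation of a dense subgroup of that group. Two related results, which we do not use, are Koberda's theorem that large powers of finitely many ordinary Dehn twists generate a right-angled Artin group \cite{Ko}, and Jaikin-Zapirain's theorem that the Magnus map of a free $\Q$-group is injective \cite{JZ}.

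The proof is analytic. Near the trivial representation, $t_\gamma^r$ defines a flow on representation spaces, in the spirit of Goldman \cite{Go}; see \cite{CFW} for flows of non-simple curves. A relation among twists then gives an identity among the solutions of certain linear differential equations. We continue this identity to a point where the solution attached to the first letter is singular. The singularity must be cancelled by another letter, and an induction turns this fact into a shortening of the word. The general idea of proving freeness by following singularities through a composition goes back at least to White's work on $x\mapsto x+1$ and $x\mapsto x^p$ \cite{Wh}. Apart from the basic theory of generalized Dehn twists, the main results we quote are a theorem of Chas and Gadgil on the Goldman bracket \cite{CG} and the Amitsur--Procesi theory of generic matrices.

\tableofcontents

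\section{Preliminaries}

We first recall generalized Dehn twists. We then collect some facts on traces of matrices, and use them to decide when a twist preserves the traces of a curve.

Throughout, $g\ge1$ is the genus of $\Sigma$, the base point $*$ lies on $\partial\Sigma$, and $\zeta\in\pi$ is the boundary loop. Mapping classes fix $\partial\Sigma$ pointwise. The boundary-parallel class counts as a curve. We use the same letter for a curve $\gamma$ and for a chosen representative in $\pi$; the centralizer of this representative is $\langle\gamma\rangle$. Two curves are \emph{disjoint} if they have disjoint representatives, and \emph{compatible} if they are equal or disjoint. We write $\ii=\sqrt{-1}$, and $2\pi$ always denotes the real number.

\subsection{Generalized Dehn twists}

Fix a free basis $x_1,\dots,x_{2g}$ of $\pi$. The completed group ring $\hA=\widehat{\R\pi}$ is the algebra of non-commutative power series in $\xi_i=\log x_i$. It is filtered by the powers of its augmentation ideal $\hI$. The \emph{order} and the \emph{leading term} of a non-zero series are the degree and the value of its lowest non-zero homogeneous part. Let $|\hA|$ be the space of formal series of cyclic words, and $a\mapsto|a|$ the projection. Filtration-preserving automorphisms and derivations of $\hA$ act on $|\hA|$.

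Give $\Sigma$ a hyperbolic metric with convex boundary for which all closed geodesics lie in the interior. For a curve $\gamma$, let $\ell_\gamma$ be its oriented axis in the universal cover. For $x,h\in\pi$, let $\varepsilon_\gamma(x,h)$ be the algebraic intersection number of $h\ell_\gamma$ with a path from $\tilde*$ to $x\tilde*$. It depends only on the coset $h\langle\gamma\rangle$, it vanishes for all but finitely many cosets, and
\begin{equation}\label{cocycle}
\varepsilon_\gamma(xy,h)=\varepsilon_\gamma(x,h)+\varepsilon_\gamma(y,x^{-1}h).
\end{equation}
Below, $\sum_h$ is a sum over a fixed set of representatives of $\pi/\langle\gamma\rangle$.

The action of free loops on based loops \cite{KK1} is a continuous linear map $\sigma$ from $|\hA|$ to the continuous derivations of $\hA$. In our notation it is given by $\sigma(|1|)=0$ and
\begin{equation}\label{sigma}
\sigma(|\gamma^q|)(x)=q\sum_h\varepsilon_\gamma(x,h)\,h\gamma^qh^{-1}x\qquad(x\in\pi).
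\end{equation}
Put $D_\gamma=\sigma(\frac12|(\log\gamma)^2|)$. By (\ref{sigma}),
\begin{equation}\label{D}
D_\gamma(x)=\sum_h\varepsilon_\gamma(x,h)\,h(\log\gamma)h^{-1}x.
\end{equation}
This derivation preserves $\hI$. On $\hI/\hI^2=H_1(\Sigma;\R)$ it induces the map $[x]\mapsto([\gamma]\cdot[x])[\gamma]$, which has square zero. Hence $D_\gamma$ is nilpotent modulo every $\hI^d$. So $t_\gamma^r=\exp(rD_\gamma)$ is an automorphism of $\hA$ which, modulo every $\hI^d$, is polynomial in $r$. We put $t_\gamma=t^1_\gamma$.

We use the following facts from \cite{KK1}, \cite[\S\S2.2, 2.3, 3.1]{Ku} and \cite{MT}; see also \cite[\S2]{KMT}. Their proofs are the same over $\Q$ and over $\R$.
\begin{enumerate}
\item[(F1)] The map $\sigma$ is injective on $|\hI|$. If $w$ is a filtration-preserving automorphism of $\hA$ with $w(\zeta)=\zeta$, then $w\sigma(a)w^{-1}=\sigma(w(a))$. Mapping classes and the $t_\gamma^r$ are such automorphisms.
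\item[(F2)] The derivation $\sigma(a)$ acts on $|\hA|$ as the Goldman bracket with $a$, and $\sigma$ is a Lie algebra homomorphism. Hence $D_\gamma|(\log\gamma)^2|=0$ for every $\gamma$, the derivations $D_\alpha$ and $D_\beta$ commute if $\alpha$ and $\beta$ are compatible, and $D_\gamma|(\log\gamma)^p|=0$ for all $p$ if $\gamma$ is simple.
\item[(F3)] Distinct conjugacy classes of $\pi$ are linearly independent in $|\hA|$.
\item[(F4)] The group $\M$ acts faithfully on $\hA$. If $\gamma$ is simple, then $t_\gamma$ is the right handed Dehn twist along $\gamma$.
\end{enumerate}

\begin{lem}\label{simple}
A simple curve has a representative $\gamma\in\pi$ for which there is $x\in\pi\setminus\langle\gamma\rangle$ such that either $t_\gamma^r(x)=\gamma^rx$ for all $r\in\R$, or $t_\gamma^r(x)=\gamma^rx\gamma^{-r}$ for all $r\in\R$. Here $\gamma^r=\exp(r\log\gamma)$.
\end{lem}

\begin{proof}
For integers $r$ these are the standard formulas for a non-separating and a separating Dehn twist. Both sides are polynomial in $r$ modulo every $\hI^d$.
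\end{proof}

\subsection{Traces and generic matrices}

Let $X=(X_1,\dots,X_{2g})$ be a tuple of $N\times N$ matrices with indeterminate entries. Substituting $X_i$ for $\xi_i$ in $a\in\hA$ gives a matrix $a(X)$ over $\C[[X]]$. For $u\in\hI$, put
\[
P_u(z,X)=\det(z-u(X)).
\]
For numerical $X$, let $\rho_X$ be the representation of $\pi$ with $\rho_X(x_i)=\exp X_i$.

\begin{lem}\label{generic}
\begin{enumerate}
\item If $\tr a(X)=0$, then $|a|$ vanishes in all degrees $\le N$.
\item Let $u\in\hI$ be non-zero of order $d$, and let $N>d$ be prime. Then $P_u$ is irreducible over the fraction field of $\C[[X]]$.
\item In the situation of (2), suppose $u(X)$ converges on a complex ball $\mathcal B$ about $0$. Let $Q(z,X)$ be a polynomial in $z$ with holomorphic coefficients on $\mathcal B$. If $Q$ and $P_u$ have a common root for all $X$ in a non-empty open subset of $\mathcal B\cap\mathfrak u(N)^{2g}$, then $P_u$ divides $Q$. In particular, if $u'\in\hI$ converges on $\mathcal B$ and $Q(z,X)=P_{u'}(z-z_0,X)$, then $z_0=0$ and $P_u=P_{u'}$.
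\end{enumerate}
\end{lem}

\begin{proof}
(1) Given a word $\xi_{i_1}\cdots\xi_{i_d}$ with $1\le d\le N$, let $X_i$ be the sum of the matrix units $E_{l,l+1}$ over the $l$ with $i_l=i$, the indices being read modulo $d$. A word of length $d$ has non-zero trace at this $X$ exactly when it is a rotation of the given one.

(2) Let $u^0$ be the leading term of $u$. Take a word occurring in $u^0$ and use the same matrices without reducing the indices modulo $d$. Then $u^0(X)$ is a non-zero multiple of $E_{1,d+1}$. So the generic value $u^0(X)$ is not scalar. By theorems of Amitsur and Procesi (see \cite{Fo}), the generic matrices generate a domain whose ring of central fractions is a division algebra of degree $N$, with center the field of invariants $\C(X)^{PGL_N}$. Since $N$ is prime, $u^0(X)$ generates an extension of degree $N$ of the center. Thus $P_{u^0}$ is irreducible over the center. Its monic factors over $\C(X)$ are fixed by the connected group $PGL_N$, so it is irreducible in $\C[z,X]$.

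Suppose $P_u$ is a product of two monic polynomials of positive degree. Their coefficients lie in $\C[[X]]$, and at $X=0$ both become positive powers of $z$. Give $z$ weight $d$ and the entries of $X$ weight $1$. The lowest weight parts of the two factors are non-constant polynomials with product $P_{u^0}$. This is a contradiction.

(3) The resultant of $P_u$ and $Q$ vanishes on an open subset of a real form, hence on $\mathcal B$. Apply (2). For the last assertion, compare degrees in $z$ and put $X=0$.
\end{proof}

\begin{dfn}
For $u,u'\in\hI$, write $u'\sim u$ if $|u'^p|=|u^p|$ for all $p\ge1$. Write $u'\approx u$ if $u'\sim\kappa u$ for some $\kappa\in\R$.
\end{dfn}

\begin{lem}\label{equiv}
\begin{enumerate}
\item If $u\in\hI$ is non-zero, then $|u^p|\ne0$ for some odd $p$. In particular, $\approx$ is an equivalence relation on $\hI\setminus\{0\}$.
\item Let $D$ be a filtration-preserving derivation which is nilpotent modulo every $\hI^d$. If $e^D(u)\approx u$, then $D|u^p|=0$ for all $p$.
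\item For $1\ne h\in\pi$, we have $\rho(h)\ne1$ for all $\rho$ outside a nowhere dense analytic subset of $\Hom(\pi,SU(2))$. For every curve $\gamma$, we have $D_\gamma\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise $P_u$ is an odd polynomial in $z$ for every odd $N$, contrary to Lemma \ref{generic}(2).

(2) Modulo each step of the filtration, $|u^p|$ is zero or an eigenvector of the unipotent map $e^D$. So it is fixed by $e^D$, and killed by its logarithm $D$.

(3) The group $SU(2)$ is connected and contains a free group of rank $2g$. This gives the first assertion. It follows that $\tr\big((\log\rho(\gamma))^2\big)<0$ for some unitary $\rho$ arbitrarily near the trivial representation. So $|(\log\gamma)^2|\ne0$, and (F1) applies.
\end{proof}

\subsection{Twists preserving the traces of a curve}

Chas and Gadgil \cite{CG} show that, for suitable large $p$ and $q$, the number of terms of the Goldman bracket $[\beta^q,\alpha^p]$ computes the intersection number of $\alpha$ and $\beta$, or the self-intersection number if $\alpha=\beta$. We need only the following consequence: \emph{if $[\beta^q,\alpha^p]=0$ for all $p,q\ge1$, then the curves $\alpha$ and $\beta$ are either distinct and disjoint, or equal and simple.}

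\begin{prop}\label{traces}
Let $\alpha,\beta$ be curves such that $D_\beta|(\log\alpha)^p|=0$ for all $p\ge1$. Then $\alpha$ and $\beta$ are either distinct and disjoint, or equal and simple.
\end{prop}

\begin{proof}
By continuity, $D_\beta|\alpha^p|=0$ for all $p\ge1$. Fix $p$ and put $y=\sum_h\varepsilon_\beta(\alpha,h)h^{-1}\alpha^ph$. By (\ref{sigma}) and (\ref{D}),
\[
0=D_\beta|\alpha^p|=p\,|y\log\beta|,\qquad[\beta^q,\alpha^p]=pq\,|y\beta^q|.
\]
The sum $\sum_h\varepsilon_\beta(\alpha,h)$ is the algebraic intersection number $[\beta]\cdot[\alpha]$. The degree one part of $|y\log\beta|$ is $([\beta]\cdot[\alpha])[\beta]$, so this number is zero. Hence $\tr\rho(y)=0$ for every representation $\rho$.

Let $N$ be a large prime. By Lemma \ref{generic}(2) applied to $\beta-1$, the characteristic polynomial of $\rho(\beta)$ is irreducible over the function field of $\Hom(\pi,GL_N(\C))$. Let $Z$ be a connected component of the variety of tuples $(\rho,\mu_1,\dots,\mu_N)$, where the $\mu_b$ are distinct and are the eigenvalues of $\rho(\beta)$. It is a finite unramified Galois covering of a dense open subset of $\Hom(\pi,GL_N(\C))$. Its Galois group $\Gamma\subset S_N$ is transitive, so it contains an $N$-cycle. Put $y_b=\tr(\Pi_b\rho(y))$, where $\Pi_b$ is the spectral projection of $\rho(\beta)$ for $\mu_b$. These are regular functions on $Z$, permuted by $\Gamma$. The space
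\[
\Lambda=\Big\{(n_b)\in\Q^N:\ \sum_bn_by_b=0\text{ on }Z\Big\}
\]
is $\Gamma$-invariant and contains $(1,\dots,1)$.

For $\rho$ near the trivial representation we have $\sum_by_b\log\mu_b=0$. Continuing this identity along a loop in $Z$ shows that the vector of winding numbers of the $\mu_b$ lies in $\Lambda$. The function $\mu_1/\mu_2$ is not constant, since it never equals $1$ but takes values arbitrarily close to $1$. It therefore has a zero or a pole along a boundary divisor of a smooth compactification of $Z$, and so it has non-zero winding number along some loop. Thus $\Lambda$ is larger than $\Q(1,\dots,1)$. Since $N$ is prime, an $N$-cycle acts irreducibly on $\Q^N/\Q(1,\dots,1)$. Hence $\Lambda=\Q^N$, that is, all $y_b$ vanish.

It follows that $\tr\rho(y\beta^q)=\sum_by_b\mu_b^q=0$ for all $\rho$ and $q$. As $N$ is arbitrarily large, Lemma \ref{generic}(1) and (F3) give $[\beta^q,\alpha^p]=0$. The theorem of Chas and Gadgil finishes the proof.
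\end{proof}

\begin{cor}\label{moves}
If $\gamma$ is a non-simple curve, then $D_\gamma|(\log\gamma)^p|\ne0$ for some $p$, and $t_\gamma^r(\log\gamma)\not\approx\log\gamma$ for every $r\ne0$.
\end{cor}

\begin{proof}
Combine Proposition \ref{traces} and Lemma \ref{equiv}(2).
\end{proof}

\section{Generalized Dehn twists as flows}

In this section we attach linear differential equations to a product of twists. Fix curves $\gamma_1,\dots,\gamma_k$ and non-zero real numbers $r_1,\dots,r_k$. Put
\[
w=t_{\gamma_1}^{r_1}\cdots t_{\gamma_k}^{r_k},\qquad
w_j(s)=t_{\gamma_1}^{r_1}\cdots t_{\gamma_{j-1}}^{r_{j-1}}t_{\gamma_j}^{sr_j},\qquad
u_j(s)=w_j(s)(\log\gamma_j).
\]
By (F2), $|u_j(s)^2|$ is independent of $s$. The leading term of $u_j(s)$ is also independent of $s$. Indeed, if $[\gamma_j]\neq 0$ in homology then $t_{\gamma_j}^r$ fixes $[\gamma_j]$, and otherwise $t_{\gamma_j}^r$ acts trivially on the associated graded algebra.

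\subsection{Flows on representation spaces}

Let $G$ be a complex linear algebraic group, and let $\one$ be the trivial representation in $\Hom(\pi,G)=G^{2g}$. Near $\one$ we use the coordinates $X\in\mathfrak g^{2g}$, $\rho=\rho_X$. For a curve $\gamma$, the formula
\begin{equation}\label{field}
\dot\rho(x_i)=\sum_h\varepsilon_\gamma(x_i,h)\,\rho(h)\big(\log\rho(\gamma)\big)\rho(h)^{-1}\rho(x_i)
\end{equation}
defines a holomorphic vector field near $\one$. It vanishes at $\one$, so its flow for times in a given bounded set is defined on a neighborhood of $\one$. The flow commutes with homomorphisms of groups, and for real times it preserves the representations with values in a given real Lie subgroup.

As a derivation of formal functions at $\one$, the field (\ref{field}) sends $a(X)$ to $(D_\gamma a)(X)$. This holds for $a=x_i$ by (\ref{D}), and hence for all $a\in\hA$. So the flow at time $r$ pulls $a(X)$ back to $(t_\gamma^ra)(X)$.

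Let $\rho_{j,s}$ be obtained from $\rho$ by following the fields of $\gamma_1,\dots,\gamma_{j-1},\gamma_j$, in this order, for the times $r_1,\dots,r_{j-1},sr_j$. There is a connected neighborhood $\U$ of $\one$ such that $\rho_{j,s}$ and $\log\rho_{j,s}(\gamma_j)\in\mathfrak g$ are defined and holomorphic for $\rho\in\U$ and $|s|<2$. For $\rho=\rho_X$ and real $s$, the Taylor series of $\rho_{j,s}(x)$ is $(w_j(s)x)(X)$. In particular, the Taylor series of $\log\rho_{j,s}(\gamma_j)$ is $u_j(s)(X)$.

\subsection{The linear equations}

Let $V$ be a finite-dimensional rational representation of $G$. A homomorphism $\pi\to V\rtimes G$ is a pair $(c,\rho)$, where $\rho\in\Hom(\pi,G)$ and $c\colon\pi\to V$ is a cocycle: $c(xy)=c(x)+\rho(x)c(y)$. We identify $c$ with $(c(x_i))_i\in V^{2g}$. Let $U$ be the action of $\log\rho(\gamma)\in\mathfrak g$ on $V$, and put $B(z)=z/(e^z-1)$. Near the identity, the logarithm of $(c(\gamma),\rho(\gamma))$ is $(B(U)c(\gamma),\log\rho(\gamma))$. So for the group $V\rtimes G$, the field (\ref{field}) consists of the same equation for $\rho$ together with
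\[
\dot c(x_i)=\sum_h\varepsilon_\gamma(x_i,h)\Big(\rho(h)B(U)c(\gamma)+\rho(h)U\rho(h)^{-1}\big(c(x_i)-c(h)\big)\Big).
\]
Taking $\gamma=\gamma_j$, and $\rho_{j,s}$ in place of $\rho$, we obtain a linear equation on $V^{2g}$:
\begin{equation}\label{ode}
\frac{dc}{ds}=r_j\Big(\mathsf H+\mathsf P\,B(U_j(s))\,\mathsf Q\Big)c.
\end{equation}
Here $U_j(s)$ is the action of $\log\rho_{j,s}(\gamma_j)$ on $V$,
\[
\mathsf Qc=c(\gamma_j),\qquad
\mathsf Pv=\Big(\sum_h\varepsilon_{\gamma_j}(x_i,h)\rho_{j,s}(h)v\Big)_i,
\]
and $\mathsf H$ collects the remaining terms. The maps $U_j,\mathsf H,\mathsf P,\mathsf Q$ are holomorphic for $\rho\in\U$ and $|s|<2$. Note that $\U$ does not depend on $V$.

The poles of $B$ are the points of $2\pi\ii\Z\setminus\{0\}$. Consider the open set of those $\rho\in\U$ for which no $U_j(s)$ with $0\le s\le1$ has an eigenvalue at such a point. Let $\U_V$ be its connected component containing $\one$. For $\rho\in\U_V$, let
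\[
M_j(\rho)\in GL(V^{2g})
\]
be the solution operator of (\ref{ode}) from $s=0$ to $s=1$. It is holomorphic on $\U_V$. Near the trivial representation, the composite of the $k$ flows on $\Hom(\pi,V\rtimes G)$ is $(c,\rho)\mapsto(M_k\cdots M_1c,\rho_{k,1})$.

\subsection{Mapping classes and homology cobordisms}

A \emph{homology cobordism} of $\Sigma$ is a compact oriented $3$-manifold $C$, with boundary identified with $\partial(\Sigma\times[-1,1])$, such that the two inclusions $\iota_\pm\colon\Sigma\to C$ induce isomorphisms on homology. Rational coefficients suffice for everything below. By Stallings' theorem \cite{St}, the maps $\iota_\pm$ induce isomorphisms of completed group rings. The automorphism of $\hA$ \emph{induced by} $C$ is $\iota_-^{-1}\iota_+$. Mapping classes are induced by mapping cylinders.

\begin{lem}\label{rhs}
Suppose $w$ is induced by a homology cobordism. After shrinking $\U$, the following holds for every $V$. There is a holomorphic function $\chi$ on $\U$ with $\chi(\one)\ne0$ such that $\chi M_k\cdots M_1$ extends holomorphically from $\U_V$ to $\U$. If $w\in\M$, one can take $\chi=1$.
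\end{lem}

\begin{proof}
If $w\in\M$, then $(M_k\cdots M_1c)(x_i)=c(w(x_i))$ for $\rho$ near $\one$. The right hand side is holomorphic in $\rho$ everywhere, and the identity persists on the connected set $\U_V$.

In general, $C$ is obtained from a collar of $\iota_-(\Sigma)$ by attaching $1$-handles and $2$-handles. The homological condition gives a presentation
\[
\pi_1(C)=\langle x_1,\dots,x_{2g},y_1,\dots,y_e\mid R_1,\dots,R_e\rangle
\]
in which the matrix of exponent sums of the $y_l$ in the relators is invertible over $\Q$. By the implicit function theorem, each $\rho\in\Hom(\pi,G)$ near $\one$ has a unique extension $\tilde\rho$ to $\pi_1(C)$ near the trivial representation, and $\tilde\rho$ is holomorphic in $\rho$. Shrink $\U$ so that $\tilde\rho$ is defined on it. The formal solution of the equations is also unique, so the Taylor series of $\tilde\rho_X(y_l)$ is $(\iota_-^{-1}y_l)(X)$. Therefore $\rho_{k,1}=\tilde\rho\circ\iota_+$ near $\one$.

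The same argument applies to $V\rtimes G$. It gives $(M_k\cdots M_1c)(x_i)=\tilde c(\iota_+x_i)$ for $\rho$ near $\one$, where $\tilde c$ is the $\tilde\rho$-cocycle extending $c$. The values $\tilde c(y_l)$ solve the square linear system $\tilde c(R_1)=\dots=\tilde c(R_e)=0$. Its coefficients are holomorphic on $\U$, and its determinant $\chi$ is non-zero at $\one$. Apply Cramer's rule and the connectedness of $\U_V$.
\end{proof}

\section{Cancellation in a product of twists}

This section contains the analytic part of the argument. We keep the notation of Section 3.

\subsection{Statement and outline}

\begin{thm}\label{cancel}
Let $w=t_{\gamma_1}^{r_1}\cdots t_{\gamma_k}^{r_k}$, where $k\ge1$ and the $r_j$ are non-zero real numbers. Assume one of the following.
\begin{enumerate}
\item[(i)] The curve $\gamma_1$ is non-simple, and $w$ is induced by a homology cobordism (for instance, $w\in\M$).
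\item[(ii)] The curve $\gamma_1$ is simple, $r_1\notin\Z$, and $w\in\M$.
\end{enumerate}
Then $u_j(s)\approx\log\gamma_1$ for some $j\ge2$ and some $s\in\{0,1\}$.
\end{thm}

We use the group $G=SL_2(\C)\times GL_N(\C)^3$ and the module
\[
V=\Sym^m\C^2\otimes\C^N\otimes\C^N\otimes\C^N.
\]
For large $m$, the first factor lets an eigenvalue of $U_1(0)$ reach $2\pi\ii$ while $\rho$ stays in $\U$. At such a point $M_1$ is singular. If the conclusion of the theorem fails, the other three factors can be chosen so that $M_2,\dots,M_k$ continue holomorphically to this point. This contradicts Lemma \ref{rhs}.

For the rest of the section, assume that the conclusion fails. Put $u=u_1(0)=\log\gamma_1$. In case (ii), choose the representative $\gamma_1$ and an element $x$ as in Lemma \ref{simple}; changing the representative does not change the $\approx$-class of $u$. Let $J=\{1,\dots,k\}$ in case (i) and $J=\{2,\dots,k\}$ in case (ii), and put
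\[
\mathcal E=\{(j,s)\in J\times[0,1]:\ u_j(s)\approx u\}.
\]
If $\gamma_j$ is simple, then $u_j(s)\sim u_j(0)$ for all $s$ by (F2). If $\gamma_j$ is non-simple, then $u_j(s)\approx u_j(s')$ only for $s=s'$, by Corollary \ref{moves}. Our assumption therefore gives:
\begin{enumerate}
\item[(E)] The set $\mathcal E$ is finite. If $(j,s)\in\mathcal E$, then $\gamma_j$ is non-simple, and either $0<s<1$ or $(j,s)=(1,0)$.
\end{enumerate}

\subsection{Independence of eigenvalues}

Fix an odd prime $N$, larger than the orders of all the $\log\gamma_j$, with the following two properties for all $j$ and all real $s,\kappa$.
\begin{enumerate}
\item[(N1)] If $P_{u_j(s)}=P_{\kappa u}$, then $u_j(s)\sim\kappa u$.
\item[(N2)] If $\gamma_j$ is non-simple, then $\partial_sP_{u_j(s)}\ne0$.
\end{enumerate}
Every large prime will do. Indeed, by Lemma \ref{generic}(1), the equality in (N1) implies that $|u_j(s)^p|=\kappa^p|u^p|$ in degrees $\le N$, for all $p$. The same equalities in all degrees form a system of polynomial equations in $(s,\kappa)$, which is equivalent to a finite subsystem. For (N2), take $p$ as in Corollary \ref{moves}. Then
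\[
\partial_s|u_j(s)^p|=r_j\,w_j(s)\big(D_{\gamma_j}|(\log\gamma_j)^p|\big)
\]
is non-zero, of order independent of $s$, and Lemma \ref{generic}(1) applies again.

Now fix $G=SL_2(\C)\times GL_N(\C)^3$ and a neighborhood $\U$ as in Lemma \ref{rhs}. We take $\U$ to be a product of coordinate balls, the last three being the same ball $\mathcal B$. For $X\in\mathcal B\cap\mathfrak u(N)^{2g}$ and $s\in[0,1]$, the matrix $u_j(s)(X)$ is skew-Hermitian. Write its eigenvalues as $\ii\lambda_{j,b}(s,X)$, with $\lambda_{j,1}\le\dots\le\lambda_{j,N}$. They are analytic wherever they are distinct.

\begin{lem}\label{eigen}
Let $O'$ be a ball in $\mathcal B\cap\mathfrak u(N)^{2g}$ on which every $u_j(s)(X)$, $0\le s\le1$, has distinct eigenvalues. None of the following functions is constant on $O'$:
\begin{enumerate}
\item $\lambda_{1,1}(0,\cdot)$;
\item $\lambda_{j,b}(s,\cdot)-\kappa\lambda_{1,1}(0,\cdot)$, where $u_j(s)\not\approx u$ and $\kappa\in\R$;
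\item $\partial_s\lambda_{j,b}(s,\cdot)$, where $\gamma_j$ is non-simple.
\end{enumerate}
\end{lem}

\begin{proof}
We use Lemma \ref{generic}(3). If the first function were constant, we would have $P_u=z^N$, which is reducible. If the second were constant, we would have $P_{u_j(s)}=P_{\kappa u}$, contrary to (N1). Suppose the third is a constant $z_0$, and put $P=P_{u_j(s)}$. Then $\partial_sP+\ii z_0\,\partial_zP$ vanishes at $z=\ii\lambda_{j,b}$. Its degree in $z$ is less than $N$, so it is zero. Putting $X=0$ gives $z_0=0$. Thus $\partial_sP=0$, contrary to (N2).
\end{proof}

\subsection{Reaching a pole}

Choose a finite set $S\subset\pi$ of representatives of distinct cosets $h\langle\gamma_1\rangle$, which includes
\begin{itemize}
\item the cosets on which some $\varepsilon_{\gamma_1}(x_i,\cdot)$ is non-zero,
\item the cosets of the inverses of the group elements occurring in the Fox derivatives $\partial\gamma_1/\partial x_i$,
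\item the coset of $1$ and, in case (ii), that of $x$.
\end{itemize}
For distinct $h,h'\in S$, the commutator $[h^{-1}h',\gamma_1]$ is non-trivial.

For $\rho\in\Hom(\pi,SL_2(\C))$ near $\one$, consider
\[
\det\log\rho_{j,s}(\gamma_j)=-\tfrac12\tr\big((\log\rho_{j,s}(\gamma_j))^2\big).
\]
This is independent of $s$, because $|u_j(s)^2|$ is. On $SU(2)$-representations it is non-negative. It is not identically zero there, by Lemma \ref{equiv}(3) and because $\rho\mapsto\rho_{j,0}$ is a local diffeomorphism fixing $\one$.

Take a generic $Y\in\mathfrak{su}(2)^{2g}$ and put $\rho^\tau=\rho_{\tau Y}$. Along this line, none of the $k$ determinants vanishes identically, and none of the above commutators is sent identically to $1$. Each determinant is non-negative for real $\tau$, so it has a holomorphic square root near $\tau=0$. Hence there is $\delta>0$ with the following properties.
\begin{itemize}
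\item For $|\tau|<\delta$, the representation $\rho^\tau$ lies in the first factor of $\U$. The eigenvalues of $\log\rho^\tau_{j,s}(\gamma_j)$ are $\pm\ii\phi_j(\tau)$, where $\phi_j$ is holomorphic, real for real $\tau$, and zero at $0$.
\item For $0<\tau<\delta$, we have $\phi_j(\tau)>0$, $\phi_j'(\tau)\ne0$, and $\rho^\tau([h^{-1}h',\gamma_1])\ne1$ for distinct $h,h'\in S$.
\end{itemize}

Choose an integer $m\ge|S|$ so large that
\[
m\phi_1(\tau_0)=2\pi\quad\text{for some }\tau_0\in(0,\delta).
\]
This fixes $V$ and the function $\chi$ of Lemma \ref{rhs}. For $X=(X^1,X^2,X^3)\in(\mathcal B\cap\mathfrak u(N)^{2g})^3$, we write $(\tau,X)$ for the point $(\rho^\tau,\rho_{X^1},\rho_{X^2},\rho_{X^3})$ of $\U$. At this point, the eigenvalues of $U_j(s)$ for $0\le s\le1$ are
\[
\ii\big(n\phi_j(\tau)+\Theta_{j,b}(s,X)\big),\qquad
\Theta_{j,b}(s,X)=\sum_{l=1}^3\lambda_{j,b_l}(s,X^l),
\]
where $n\in\{-m,-m+2,\dots,m\}$ and $b=(b_1,b_2,b_3)\in\{1,\dots,N\}^3$.

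Call $(j,n)$ \emph{resonant} if $n\phi_j(\tau_0)\in2\pi\Z\setminus\{0\}$. For instance, $(1,m)$ is resonant. For resonant $(j,n)$, put
\[
F_{j,n,b}(s,\tau,X)=n\big(\phi_j(\tau)-\phi_j(\tau_0)\big)+\Theta_{j,b}(s,X).
\]
Choose a small disk $\Delta$ centered at $\tau_0$, and then a small ball $\mathcal O$ centered at $X=0$, such that the following hold for $\tau\in\Delta$, $X\in\mathcal O$ and $s\in[0,1]$.
\begin{itemize}
\item Each $\phi_j$ is injective on $\Delta$, and $\chi(0,X)\ne0$.
\item The eigenvalue of $U_j(s)$ indexed by $(n,b)$ is a pole of $B$ if and only if $(j,n)$ is resonant and $F_{j,n,b}(s,\tau,X)=0$.
\item With $b^0=(1,1,1)$, the equation $F_{1,m,b^0}(0,\tau,X)=0$ has a solution $\tau=\tau(X)$ in $\Delta\cap\R$.
\end{itemize}
Let $\Delta^+$ be the open upper half of $\Delta$.

\begin{lem}\label{half}
For $X\in\mathcal O$ and $\tau\in\Delta^+$, the point $(\tau,X)$ lies in $\U_V$. For fixed $X$, the function $\tau\mapsto M_k\cdots M_1$ on $\Delta^+$ extends meromorphically to $\Delta$. In case (ii) the extension is holomorphic.
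\end{lem}

\begin{proof}
Since $\phi_j$ is injective on $\Delta$ and commutes with conjugation, it takes no real value on $\Delta^+$. The $\Theta_{j,b}$ are real, so no $F_{j,n,b}$ vanishes on $[0,1]\times\Delta^+\times\mathcal O$. For $X=0$, an eigenvalue is a pole of $B$ only for $\tau$ in a discrete subset of the disk $|\tau|<\delta$, and this subset does not contain $0$. So the connected set $\Delta^+\times\mathcal O$ lies in the component $\U_V$. The rest follows from Lemma \ref{rhs}, since $\chi(\cdot,X)$ is not identically zero.
\end{proof}

\subsection{General position}

We first separate the poles belonging to a single letter.

\begin{lem}\label{sep}
There is a product of balls $O=O_1\times O_2\times O_3\subset\mathcal O$ such that, for all $X\in O$, all $j$ and all $s\in[0,1]$, each $u_j(s)(X^l)$ has distinct eigenvalues, and the numbers $\Theta_{j,b}(s,X)/n$ are distinct for distinct pairs $(n,b)$ with $(j,n)$ resonant. In particular, for given $j,s,\tau$ and $X\in O$, at most one of the $F_{j,n,b}$ vanishes.
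\end{lem}

\begin{proof}
Let $u_j^0$ be the leading term of $u_j(s)$, and $d_j$ its degree. As $\epsilon\to0$, we have $\epsilon^{-d_j}u_j(s)(\epsilon X^l)\to u_j^0(X^l)$ uniformly in $s$. So it is enough to find one $X$ having the stated properties with $u_j^0$ in place of $u_j(s)$. A small neighborhood of $\epsilon X$ then serves as $O$.

By Lemma \ref{generic}(2), there is a ball in $\mathfrak u(N)^{2g}$ on which each $u_j^0$ has distinct eigenvalues $\ii\lambda^0_{j,1},\dots,\ii\lambda^0_{j,N}$. Suppose that
\[
\frac1n\sum_l\lambda^0_{j,b_l}(X^l)=\frac1{n'}\sum_l\lambda^0_{j,b'_l}(X^l)
\]
for all $X^1,X^2,X^3$ in this ball. Then each $\lambda^0_{j,b_l}/n-\lambda^0_{j,b'_l}/n'$ is constant. By Lemma \ref{generic}(3), the constants are zero and $P_{u_j^0/n}=P_{u_j^0/n'}$. The constant term in $z$ of this irreducible polynomial is non-zero, so $n^N=n'^N$. As $N$ is odd, $n=n'$, and then $b=b'$. Thus a generic $X$ has the required properties.
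\end{proof}

On $O$, the function $\tau(X)$ is analytic. Put $K_{j,n,b}(s,X)=F_{j,n,b}(s,\tau(X),X)$.

\begin{lem}\label{sard}
For almost every $X\in O$ the following holds, for all $j\in J$, all resonant $(j,n)$ and all $b$. Every zero of $K_{j,n,b}(\cdot,X)$ in $[0,1]$ is simple. It lies in $(0,1)$, except for the zero $s=0$ of $K_{1,m,b^0}$ in case (i).
\end{lem}

\begin{proof}
Fix $j,n,b$ and write $K=K_{j,n,b}$. For $s\in[0,1]$ and $\kappa\in\R$, consider the covectors
\[
\omega_l(s,\kappa)=d\lambda_{j,b_l}(s,X^l)-\kappa\,d\lambda_{1,1}(0,X^l)\qquad(l=1,2,3),
\]
where $d$ is the differential in $X^l$. We claim that almost every $X$ has the following property:
\begin{enumerate}
\item[(G)] if $(j,s)\notin\mathcal E$ and $\kappa\in\R$, then $\omega_l(s,\kappa)\ne0$ for some $l$.
\end{enumerate}
By Lemma \ref{eigen}(1), for almost every $X^1$ we have $d\lambda_{1,1}(0,X^1)\ne0$. Evaluating on a fixed tangent vector, we see that $\omega_1(s,\kappa)=0$ forces $\kappa=\kappa(s)$, for an analytic function $\kappa(s)$ on $[0,1]$. Fix $s_*$ with $(j,s_*)\notin\mathcal E$. By Lemma \ref{eigen}(2), for almost every $X^2$ we have $\omega_2(s_*,\kappa(s_*))\ne0$. Then $\omega_2(s,\kappa(s))$ vanishes for only finitely many $s$. By Lemma \ref{eigen}(2) again, for almost every $X^3$ we have $\omega_3(s,\kappa(s))\ne0$ at each of these $s$ with $(j,s)\notin\mathcal E$. The set where (G) fails is $\sigma$-compact, so Fubini's theorem proves the claim.

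Differentiating the equation that defines $\tau(X)$ shows that the three components of $d_XK(s,X)$ are the $\omega_l(s,\kappa)$, with
\[
\kappa=\frac{n\phi_j'(\tau(X))}{m\phi_1'(\tau(X))}.
\]
Hence $d_XK(s,X)\ne0$ whenever $X$ satisfies (G) and $(j,s)\notin\mathcal E$.

Let $s\in\{0,1\}$ and $(j,s)\ne(1,0)$. By (E), we have $(j,s)\notin\mathcal E$. So $K(s,\cdot)$ is a non-constant analytic function, and is non-zero almost everywhere. For $(j,s)=(1,0)$, Lemma \ref{sep} shows that only $K_{1,m,b^0}$ vanishes. This proves the assertion on the position of the zeros.

The set of $(s,X)\in(0,1)\times O$ with $K=0$ and $d_XK\ne0$ is a manifold. The critical points of its projection to $O$ are the points where $\partial_sK=0$. By Sard's theorem, for almost every $X$ all zeros with $0<s<1$ and $(j,s)\notin\mathcal E$ are simple. Finally, for each of the finitely many $(j,s)\in\mathcal E$, the function
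\[
\partial_sK(s,X)=\sum_l\partial_s\lambda_{j,b_l}(s,X^l)
\]
is non-constant by (E) and Lemma \ref{eigen}(3). So it is non-zero almost everywhere.
\end{proof}

\subsection{The contradiction}

Fix $X\in O$ as in Lemma \ref{sard}, and put $\tau_1=\tau(X)$. From now on, everything is a function of $s$ and $\tau$ only. The eigenvalues are distinct in each of the four factors of $G$. So, for $(s,\tau)$ in a complex neighborhood of $[0,1]\times\{\tau_1\}$, the $\Theta_{j,b}$ are holomorphic and
\begin{equation}\label{spectral}
U_j(s)=\sum_{n,b}\ii\big(n\phi_j(\tau)+\Theta_{j,b}(s)\big)\,\Pi_{j,n,b}(s,\tau),
\end{equation}
where the $\Pi_{j,n,b}$ are complementary holomorphic projections of rank one. The coefficient of (\ref{ode}) is therefore holomorphic, except for simple poles along the zero sets of the $F_{j,n,b}$.

\begin{lem}\label{contour}
For $j\ge2$, the function $M_j$ extends from $\Delta^+$ to a holomorphic function near $\tau_1$ with invertible values. In case (i), the same holds for the solution operator of (\ref{ode}) with $j=1$ from $s=s_1$ to $s=1$, for all small $s_1>0$.
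\end{lem}

\begin{proof}
By Lemmas \ref{sep} and \ref{sard}, for $\tau=\tau_1$ the equation has finitely many singular points on the interval in question. Each of them is interior, and is a simple zero of exactly one $F_{j,n,b}$. For $\tau$ near $\tau_1$ it moves to a single point $s_*(\tau)$, depending holomorphically on $\tau$. For $\tau\in\Delta^+$ this point is not real, so it stays on one side of the real axis. Replace the interval by a path which passes each $s_*(\tau_1)$ along a small semicircle on the opposite side. For $\tau\in\Delta^+$ near $\tau_1$, this does not change the solution operator. The new path avoids the singular points for all $\tau$ near $\tau_1$.
\end{proof}

Together with Lemma \ref{half}, this shows:
\begin{enumerate}
\item[(M)] In case (i), the solution operator for $j=1$ from $0$ to a small $s_1>0$ extends meromorphically from $\Delta^+$ to a neighborhood of $\tau_1$. In case (ii), $M_1$ extends holomorphically.
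\end{enumerate}
We show that (M) is false. Write $\gamma=\gamma_1$, $r=r_1$, $F=F_{1,m,b^0}$ and $\Pi=\Pi_{1,m,b^0}$. Give $V$ a Hermitian product invariant under $SU(2)\times U(N)^3$. At $(s,\tau)=(0,\tau_1)$ the representation $\rho$ is unitary, and $\Pi$ is the orthogonal projection onto a unit vector $v$. We have $U_1(0)v=2\pi\ii v$, and hence $\rho(\gamma)v=v$.

\begin{lem}\label{residue}
At $(s,\tau)=(0,\tau_1)$, the vectors $\rho(h)v$, $h\in S$, are linearly independent. The operator $\mathsf P\Pi\mathsf Q$ has rank one, and its trace lies in $\ii\R$.
\end{lem}

\begin{proof}
We have $v=e^m\otimes v'$, where $e\in\C^2$ is an eigenvector of $\rho^{\tau_1}(\gamma)$. Two elements of $SU(2)$ with a common eigenvector commute. By the choice of $\delta$, the vectors $\rho^{\tau_1}(h)e$, $h\in S$, are therefore pairwise non-proportional. Since $m\ge|S|$, their $m$th powers are linearly independent by the Vandermonde determinant. So the $\rho(h)v$ are linearly independent.

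As $D_\gamma\ne0$, some $\varepsilon_\gamma(x_i,\cdot)$ is non-zero. Hence $\mathsf Pv\ne0$. Next,
\[
\langle\mathsf Qc,v\rangle=\sum_i\Big\langle c(x_i),\ \rho\big(\overline{\partial\gamma/\partial x_i}\big)v\Big\rangle,
\]
where the bar inverts group elements. The image of $(\partial\gamma/\partial x_i)_i$ in $\Z[\langle\gamma\rangle\backslash\pi]^{2g}$ is non-zero. Indeed, it is the cycle generating $H_1$ of the covering of the bouquet of $2g$ circles that corresponds to $\langle\gamma\rangle$. By the choice of $S$, we get $\Pi\mathsf Q\ne0$. Thus $\mathsf P\Pi\mathsf Q$ has rank one.

By (\ref{cocycle}) and $\rho(\gamma)v=v$, the cocycle $\mathsf Pv$ takes the value $\sum_h\varepsilon_\gamma(y,h)\rho(h)v$ at every $y\in\pi$. Hence
\[
\tr(\mathsf P\Pi\mathsf Q)=\langle\mathsf Q\mathsf Pv,v\rangle=\sum_h\varepsilon_\gamma(\gamma,h)\langle\rho(h)v,v\rangle.
\]
The number $\langle\rho(h)v,v\rangle$ depends only on the double coset $\langle\gamma\rangle h\langle\gamma\rangle$, and is replaced by its conjugate when $h$ is inverted. We have $\varepsilon_\gamma(\gamma,1)=0$, because $\tilde*$ and $\gamma\tilde*$ lie on the same side of $\ell_\gamma$. For $h\notin\langle\gamma\rangle$, the total coefficient of the double coset is $\sum_{a\in\Z}\varepsilon_\gamma(\gamma,\gamma^ah)$. This is the intersection number of $h\ell_\gamma$ with a bi-infinite path through the points $\gamma^a\tilde*$, and thus with $\ell_\gamma$. It changes sign when $h$ is inverted. So the trace lies in $\ii\R$.
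\end{proof}

\noindent\emph{Case (i).} Near $(0,\tau_1)$, the only singular term of (\ref{ode}) is $2\pi rF^{-1}\mathsf P\Pi\mathsf Q$, because $B(\ii(2\pi+F))-2\pi/F$ is holomorphic at $F=0$. The derivatives $\partial_sF$ and $\partial_\tau F$ are real and non-zero at $(0,\tau_1)$. So $F$ vanishes along $s=s_0(\tau)$, where $s_0$ has a simple zero at $\tau_1$. Let $\mathsf R(\tau)$ be the residue of the coefficient of (\ref{ode}) at $s=s_0(\tau)$. By Lemma \ref{residue}, $\mathsf R(\tau_1)$ has rank one and trace $\nu\in\ii\R$.

The eigenvalues $0$ and $\nu$ of $\mathsf R(\tau_1)$ do not differ by a non-zero integer. The method of Frobenius \cite[Chapter 4]{CL} therefore gives a fundamental solution
\[
\Psi(s,\tau)\,(s-s_0(\tau))^{\mathsf R(\tau)},
\]
where $\Psi$ is holomorphic and invertible near $(0,\tau_1)$. (The power series for $\Psi$ converges uniformly for $\tau$ near $\tau_1$.) For small $s_1>0$ and $\tau\in\Delta^+$ near $\tau_1$, the solution operator from $0$ to $s_1$ is
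\[
\Psi(s_1,\tau)\,(s_1-s_0(\tau))^{\mathsf R(\tau)}\,(-s_0(\tau))^{-\mathsf R(\tau)}\,\Psi(0,\tau)^{-1}.
\]
All factors except the third are holomorphic and invertible near $\tau_1$. By (M), the third is single-valued around $\tau_1$. So $\exp(2\pi\ii\mathsf R(\tau))=1$ for $\tau$ near $\tau_1$. But $\mathsf R(\tau_1)^2=\nu\mathsf R(\tau_1)$, which gives
\[
\exp(2\pi\ii\mathsf R(\tau_1))=1+\frac{e^{2\pi\ii\nu}-1}{\nu}\,\mathsf R(\tau_1),
\]
the fraction being $2\pi\ii$ if $\nu=0$. Since $\nu\in\ii\R$, this is not $1$. We have a contradiction.

\medskip
\noindent\emph{Case (ii).} Put $U=U_1(0)$ and $B_r(z)=(e^{rz}-1)/(e^z-1)$. Near the trivial representation, the pair $(c,\rho)$ sends $\gamma^r$ to the affine map with linear part $e^{rU}$ and translation part $B_r(U)c(\gamma)$. According to the two alternatives of Lemma \ref{simple},
\[
(M_1c)(x)=e^{rU}c(x)+\mathsf L\,B_r(U)\,\mathsf Qc,\qquad
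\mathsf L=1\quad\text{or}\quad\mathsf L=1-e^{rU}\rho(x)e^{-rU}.
\]
This identity persists on $\U_V$. By (M), its left hand side is holomorphic at $\tau_1$. Since $r\notin\Z$, the function $B_r$ has a simple pole at $2\pi\ii$. By (\ref{spectral}) and Lemma \ref{sep}, the residue of the right hand side at $\tau_1$ is a non-zero multiple of $\mathsf L\Pi\mathsf Qc$. Lemma \ref{residue} gives $\Pi\mathsf Q\ne0$ and $\rho(x)v\ne v$. In both alternatives it follows that $\mathsf Lv\ne0$, so $\mathsf L\Pi\mathsf Q\ne0$. This is a contradiction, and Theorem \ref{cancel} is proved. \qed

\section{Proof of the main theorem}

We now deduce the presentation of $\W_R$ from Theorem \ref{cancel}.

\subsection{Statement and outline of proof}

Let $R$ be an additive group with $\Z\subset R\subset\R$. Let $\G_R$ be the group generated by the group $\M$ and by \emph{letters} $T_\gamma^r$, one for each curve $\gamma$ and each $r\in R$, subject to the following relations.
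\begin{enumerate}
\item[(R1)] $T_\gamma^rT_\gamma^{r'}=T_\gamma^{r+r'}$.
\item[(R2)] $T_\alpha^rT_\beta^{r'}=T_\beta^{r'}T_\alpha^r$ if $\alpha$ and $\beta$ are disjoint.
\item[(R3)] $fT_\gamma^rf^{-1}=T_{f(\gamma)}^r$ for $f\in\M$.
\item[(R4)] If $\gamma$ is simple, $T_\gamma^1$ is the right handed Dehn twist along $\gamma$ in $\M$.
\end{enumerate}
Since Dehn twists generate $\M$, the facts (F1), (F2) and (F4) give a surjective homomorphism $\G_R\to\W_R$ sending $T_\gamma^r$ to $t_\gamma^r$.

\begin{thm}\label{main}
The homomorphism $\G_R\to\W_R$ is an isomorphism.
\end{thm}

Let $\mathcal A$ be the right-angled Artin group with one generator for each non-simple curve, in which two generators commute when the curves are disjoint. The group $\M$ acts on $\mathcal A$ by permuting the generators.

\begin{cor}\label{raag}
The group $\W_\Z$ generated by all generalized Dehn twists is $\mathcal A\rtimes\M$, the generator of $\mathcal A$ attached to $\gamma$ being $t_\gamma$. In particular, the twists along two distinct non-simple curves generate $\Z^2$ if the curves are disjoint, and a free group of rank two otherwise.
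\end{cor}

\begin{thm}\label{cob}
An element of $\W_\Z$ is induced by a homology cobordism if and only if it lies in $\M$.
\end{thm}

By (R3), every $w\in\G_R$ can be written as
\[
w=T_1\cdots T_kf,\qquad T_j=T_{\gamma_j}^{r_j},\quad f\in\M.
\]
The least possible $k$ is the \emph{length} of $w$, and an expression attaining it is \emph{reduced}. In a reduced expression every $r_j$ is non-zero, and $r_j\notin\Z$ if $\gamma_j$ is simple, by (R3) and (R4).

We let $\G_R$ act on $\hA$ through $\W_R$, and we write $w\cdot D=wDw^{-1}$ for a derivation $D$. To the $j$th letter of a word we attach the derivation
\[
E_j=(T_1\cdots T_{j-1})\cdot D_{\gamma_j}=\sigma\big(\tfrac12|u_j(s)^2|\big),
\]
where the second equality holds for all $s$ by (F1) and (F2). The conclusion of Theorem \ref{cancel} thus implies:
\begin{enumerate}
\item[(C)] for some $j\ge2$, the derivation $E_j$ is proportional to $E_1$.
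\end{enumerate}
We will show that (C) never holds for a reduced expression. The proof is an induction on the length, carried out together with a description of those $w$ for which $w\cdot D_\beta$ commutes with $D_\alpha$.

\subsection{Relations between two twists}

\begin{lem}\label{two}
Let $\alpha$ and $\beta$ be curves.
\begin{enumerate}
\item If $D_\alpha$ and $D_\beta$ are proportional, then $\alpha=\beta$.
\item If $D_\alpha$ and $D_\beta$ commute, then $\alpha$ and $\beta$ are compatible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $D_\beta=\mu D_\alpha$, so that $|(\log\beta)^2|=\mu|(\log\alpha)^2|$ with $\mu\neq0$. Apply Theorem \ref{cancel} to the relation $t_\alpha^{\mu a}t_\beta^{-a}=1$, where $\mu a\notin\Z$. Here $u_2(0)=t_\beta^a(\log\beta)$ and $u_2(1)=\log\beta$. One of these is $\sim\kappa\log\alpha$, and necessarily $\kappa^2=\mu$. For each of the two possible $\kappa$, the condition $t_\beta^a(\log\beta)\sim\kappa\log\alpha$ is a system of polynomial equations in $a$. If it holds for infinitely many $a$, it holds for $a=0$. So in any case $\log\beta\sim\kappa\log\alpha$ for some $\kappa$.

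The series $|(\log\alpha)^p|$ and $|(\log\beta)^p|$ have rational coefficients. So $\kappa^2$ is rational, and by Lemma \ref{equiv}(1) so is an odd power of $\kappa$. Hence $\kappa=p/q$ for non-zero integers $p,q$. Summing the exponential series gives $|\beta^q|=|\alpha^p|$. By (F3), $\beta^q$ is conjugate to $\alpha^p$. Neither curve is a proper power, so $\alpha=\beta$.

(2) Assume $\alpha\ne\beta$. Apply Theorem \ref{cancel} to $t_\alpha^{1/2}t_\beta^bt_\alpha^{-1/2}t_\beta^{-b}=1$, for $b=1$ and for $b=2$. We have $E_2=E_4=D_\beta$, so (1) shows that the index $j$ given by the theorem is $3$. Now
\[
u_3(0)=\exp(\tfrac12D_\alpha+bD_\beta)(\log\alpha),\qquad u_3(1)=\exp(bD_\beta)(\log\alpha).
\]
By Lemma \ref{equiv}(2), either $\frac12D_\alpha+bD_\beta$ or $bD_\beta$ kills all the $|(\log\alpha)^p|$. Using both values of $b$, we find that $D_\beta$ kills them. Apply Proposition \ref{traces}.
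\end{proof}

\subsection{Reduction of words}

An \emph{$\alpha$-word} is a product, possibly empty, of letters $T_\gamma^r$ with $\gamma$ compatible with $\alpha$. It commutes with every $T_\alpha^r$ in $\G_R$, and it fixes $D_\alpha$.

\begin{prop}\label{reduce}
Let $w\in\G_R$ have length $k$.
\begin{enumerate}
\item For a reduced expression of $w$, none of $E_2,\dots,E_k$ is proportional to $E_1$.
\item If $\alpha,\beta$ are curves and $D_\alpha$ commutes with $w\cdot D_\beta$, then $w=yfy'$, where $f\in\M$, $y$ is an $\alpha$-word, $y'$ is a $\beta$-word, and $y,y'$ have at most $k$ letters in total.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $k$. The case $k=0$ is trivial. Let $k\ge1$, and take a reduced expression of $w$ with letters $T_1,\dots,T_k$.

(1) Suppose $E_j$ is proportional to $E_1=D_{\gamma_1}$, with $j\ge2$. Put $w''=T_2\cdots T_{j-1}$. Since $T_1$ fixes $D_{\gamma_1}$, the derivation $w''\cdot D_{\gamma_j}$ is proportional to $D_{\gamma_1}$. By (2) for $w''$, we can write $w''=yfy'$ with a $\gamma_1$-word $y$ and a $\gamma_j$-word $y'$, having at most $j-2$ letters in total. Then $D_{f(\gamma_j)}$ is proportional to $D_{\gamma_1}$, so $f(\gamma_j)=\gamma_1$ by Lemma \ref{two}(1). Therefore
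\[
T_1w''T_j=y\,T_1fT_j\,y'=y\,T_{\gamma_1}^{r_1+r_j}f\,y'.
\]
The right hand side has at most $j-1$ letters. This contradicts the minimality of $k$.

(2) By (R3), we may absorb the mapping class at the end of the reduced expression into $\beta$. So assume $w=T_1\cdots T_k$. We claim that
\begin{equation}\label{claim}
D_{\gamma_1}\text{ commutes with }D_\alpha\text{ or with }w\cdot D_\beta.
\end{equation}
For real $a,b$, the automorphisms $\varphi=t_\alpha^a$ and $\psi=wt_\beta^bw^{-1}$ commute. For $ab\ne0$, apply Theorem \ref{cancel} to the relation
\[
w\,t_\beta^b\,w^{-1}\,t_\alpha^a\,w\,t_\beta^{-b}\,w^{-1}\,t_\alpha^{-a}=1,
\]
with $w$ and $w^{-1}$ written out in letters. Its first letter is $t_{\gamma_1}^{r_1}$. The derivations attached to the letters of its eight blocks are, respectively,
\[
E_j,\quad w\cdot D_\beta,\quad\psi\cdot E_j,\quad D_\alpha,\quad\psi\varphi\cdot E_j,\quad w\cdot D_\beta,\quad\varphi\cdot E_j,\quad D_\alpha,
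\]
where $1\le j\le k$. By (C), one of them, other than that of the first letter, is proportional to $E_1=D_{\gamma_1}$. If it is $D_\alpha$ or $w\cdot D_\beta$, then (\ref{claim}) holds. By (1), it is not $E_j$ with $j\ge2$.

So we may assume that, for every $(a,b)$ with $ab\ne0$, one of the $3k$ derivations $\varphi\cdot E_j$, $\psi\cdot E_j$, $\psi\varphi\cdot E_j$ is proportional to $E_1$. Each of these $3k$ conditions defines an algebraic subset of the $(a,b)$-plane. Hence one of them holds for all $(a,b)$. Putting $a=b=0$ and using (1), we get $j=1$. Differentiating in $a$ or in $b$ at the origin, we find that $[D,E_1]$ is a multiple of $E_1$, where $D=D_\alpha$ or $D=w\cdot D_\beta$. Since $D$ is nilpotent modulo every $\hI^d$, the multiple is zero. This proves (\ref{claim}).

Put $w'=T_2\cdots T_k$. Suppose first that $D_{\gamma_1}$ commutes with $D_\alpha$. By Lemma \ref{two}(2), $T_1$ is an $\alpha$-word. So $D_\alpha$ commutes with $w'\cdot D_\beta$, and the induction hypothesis for $w'$ gives the result.

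Suppose next that $D_{\gamma_1}$ commutes with $w\cdot D_\beta$. Then it commutes with $w'\cdot D_\beta$. By induction, $w'=y_1f_1y_1'$, where $y_1$ is a $\gamma_1$-word with $p$ letters, $y_1'$ is a $\beta$-word with $q$ letters, and $p+q\le k-1$. It follows that $D_{\gamma_1}$ commutes with $D_{f_1(\beta)}$. By Lemma \ref{two}(2), $f_1^{-1}(\gamma_1)$ is compatible with $\beta$. Hence
\[
w=y_1T_1f_1y_1'=(y_1f_1)\,y_2',\qquad y_2'=T_{f_1^{-1}(\gamma_1)}^{r_1}\,y_1',
\]
and $y_2'$ is a $\beta$-word with $q+1$ letters. Now $D_\alpha$ commutes with $(y_1f_1)\cdot D_\beta=w\cdot D_\beta$, and $y_1f_1$ has length at most $p<k$. Applying the induction hypothesis to $y_1f_1$ gives the required expression for $w$, with at most $p+q+1\le k$ letters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $w=T_1\cdots T_kf$ be a reduced expression of an element of the kernel. If $k\ge1$, then $t_{\gamma_1}^{r_1}\cdots t_{\gamma_k}^{r_k}=f^{-1}\in\M$. Theorem \ref{cancel} applies and gives (C), contrary to Proposition \ref{reduce}(1). So $k=0$ and $w=f$. Since $\M$ acts faithfully, $w=1$.
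\end{proof}

\begin{proof}[Proof of Corollary \ref{raag}]
For $R=\Z$, the relations (R1) and (R4) eliminate the letters of simple curves. The relations that involve only simple curves already hold in $\M$. The relation (R2) between a simple curve $\alpha$ and a non-simple curve $\beta$ follows from (R3), since $t_\alpha(\beta)=\beta$. What remains is the standard presentation of $\mathcal A\rtimes\M$. The last assertion holds because the subgroup generated by two generators of a right-angled Artin group is a retract.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cob}]
Suppose $w\in\W_\Z=\G_\Z$ is induced by a homology cobordism, and let $w=T_1\cdots T_kf$ be a reduced expression. Changing the parametrization of the boundary, we see that $wf^{-1}$ is also induced by a homology cobordism. If $k\ge1$, then $\gamma_1$ is non-simple, because $r_1\in\Z$. Case (i) of Theorem \ref{cancel} gives (C), contrary to Proposition \ref{reduce}(1). So $w\in\M$. The converse is given by mapping cylinders.
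\end{proof}

\vspace{0.3cm}

Our proof uses that $\pi$ is free, so that its representation spaces are smooth at the trivial representation. For a closed surface, Massuyeau and Turaev \cite{MT} define generalized Dehn twists as outer automorphisms of the Malcev completion. This case is not covered here.

\begin{quest}
{\rm Does the presentation of Theorem \ref{main} hold for closed surfaces of genus at least two?}
\end{quest}

\begin{thebibliography}{99}

\bibitem{CFW} F. Camacho-Cadena, J. Farre and A. Wienhard, Invariant multi-functions and Hamiltonian flows for surface group representations, arXiv:2410.05154.

\bibitem{CG} M. Chas and S. Gadgil, The extended Goldman bracket determines intersection numbers for surfaces and orbifolds, Algebr. Geom. Topol. 16 (2016), 2813--2838.

\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of ordinary differential equations}, McGraw-Hill, 1955.

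\bibitem{Fo} E. Formanek, \emph{The polynomial identities and invariants of $n\times n$ matrices}, CBMS Regional Conference Series in Mathematics 78, Amer. Math. Soc., 1991.

\bibitem{Go} W. M. Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, Invent. Math. 85 (1986), 263--302.

\bibitem{JZ} A. Jaikin-Zapirain, Free $\Q$-groups are residually torsion-free nilpotent, arXiv:2212.00402.

\bibitem{KK1} N. Kawazumi and Y. Kuno, The logarithms of Dehn twists, Quantum Topol. 5 (2014), 347--423.

\bibitem{KK2} N. Kawazumi and Y. Kuno, Intersections of curves on surfaces and their applications to mapping class groups, Ann. Inst. Fourier 65 (2015), 2711--2762.

\bibitem{Ko} T. Koberda, Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups, Geom. Funct. Anal. 22 (2012), 1541--1590.

\bibitem{Ku} Y. Kuno, The generalized Dehn twist along a figure eight, arXiv:1104.2107.

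\bibitem{KM} Y. Kuno and G. Massuyeau, Generalized Dehn twists on surfaces and homology cylinders, arXiv:1902.02592.

\bibitem{KMT} Y. Kuno, G. Massuyeau and S. Tsuji, Generalized Dehn twists in low-dimensional topology, arXiv:1909.09496.

\bibitem{MT} G. Massuyeau and V. Turaev, Fox pairings and generalized Dehn twists, Ann. Inst. Fourier 63 (2013), 2403--2456.

\bibitem{St} J. Stallings, Homology and central series of groups, J. Algebra 2 (1965), 170--181.

\bibitem{Wh} S. White, The group generated by $x\mapsto x+1$ and $x\mapsto x^p$ is free, J. Algebra 118 (1988), 408--422.

\end{thebibliography}

\end{document}
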